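# Spiralling singularities of the fractional mean curvature flow and the failure of Huisken's monotonicity formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been an open problem whether the fractional mean curvature flow of order $s$ has an analogue of Huisken's monotonicity formula. We show that for small $s$ it does not. We construct smooth, bounded, connected sets that rotate infinitely many times while shrinking to a point. The singularity is of Type I and has a circle of distinct tangent flows, none of which is a self-shrinker. In the plane such sets exist for every small $s$. In higher dimensions they exist for every small $s$ outside an exponentially thin set, and cylindrical examples exist for every small $s$.

## 1. Introduction

Let $n\ge2$ and $s\in(0,1)$. For a smooth bounded open set $E\subset\mathbb R^n$ with outer normal $\nu$, the fractional mean curvature at $x\in\partial E$ is
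$$
H_s(x,E)=\mathrm{p.v.}\!\int_{\mathbb R^n}\frac{\mathbf 1_{E^c}(y)-\mathbf 1_E(y)}{|x-y|^{n+s}}\,dy=\frac2s\int_{\partial E}\frac{(y-x)\cdot\nu(y)}{|x-y|^{n+s}}\,d\mathcal H^{n-1}(y).\tag{1.1}
$$
The fractional mean curvature flow moves $\partial E_t$ with normal velocity $-H_s$. A *self-shrinker* is a set with $H_s=c\,(x-x_0)\cdot\nu$ for some $c>0$ and $x_0\in\mathbb R^n$. It evolves by homotheties.

### Previous results

The singularity theory of the classical mean curvature flow rests on Huisken's formula [9]. It provides a scale-invariant quantity that decreases along the flow and is constant only on self-shrinkers. As a consequence:

- tangent flows are self-shrinkers [9, 10];
- a compact solution that returns to a smaller similar copy of itself is a self-shrinker [14];
- smooth compact embedded tangent flows of multiplicity one are unique [16].

Nonlocal minimal surfaces also have a monotonicity formula [2]. For the fractional flow, Cesaroni and Novaga [4] state the analogue of Huisken's formula as an open problem. They identify it as the obstacle to a systematic study of singularities and long-time behaviour. The absence of a classification of singularities is also noted in [11].

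The known results on singularities include neckpinches [6], self-shrinkers bounded by concentric spheres [3], and the recent work [5]. The last determines for which $s$ the shrinking sphere is stable, apart from a threshold value, and constructs nonspherical convex self-shrinkers. To our knowledge, no singularity with a tangent flow other than a self-shrinker was known.

### New results

Let $\mathbb S=\partial B_1$, let $h$ be the fractional mean curvature of $B_1$, and set
$$J(x_1,x_2,x_3,\dots,x_n)=(-x_2,x_1,0,\dots,0).$$
For $k\ge2$ define
$$
\mu_k(s)=s\sum_{j=1}^{k-1}\prod_{i=0}^{j-1}\frac{2i+n+s}{2i+n-s}.
$$
Then $\mu_k'\ge k-1$, and $\mu_k(s)\asymp sk^{1+s}$ uniformly in $k$ and $s$. There is a unique $s_k\in(0,1)$ with $\mu_k(s_k)=1$, and $s_k\asymp1/k$. These are the exponents at which the shrinking sphere is degenerate.

**Theorem 1.** *For every $n\ge2$ there is $\bar s(n)>0$ with the following property. Let $0<s<\bar s(n)$. If $n\ge3$, assume also that*
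$$
|s-s_k|\ge2^{-1/s}\quad\text{for all }k\ge2.\tag{1.2}
$$
*Then there are $\omega\ne0$ and a bounded connected open set $E\subset\mathbb R^n$, with smooth boundary and barycentre $0$, such that*
$$
H_s(x,E)=h\,(x+\omega Jx)\cdot\nu\quad\text{on }\partial E,\qquad Jx\cdot\nu\not\equiv0.\tag{1.3}
$$

Condition (1.2) removes from $(0,t)$ a set of measure $O(e^{-c/t})$.

By (1.3) and scaling, the sets
$$
E_t=\rho(t)\,e^{\omega\log\rho(t)\,J}E,\qquad \rho(t)=\big((1+s)h|t|\big)^{1/(1+s)},\qquad t<0,\tag{1.4}
$$
form a smooth fractional mean curvature flow. It becomes extinct at the origin at time $0$. Its second fundamental form is $O(|t|^{-1/(1+s)})$, so the singularity is of Type I.

**Corollary 2.** *Let $n,s$ be as in Theorem 1.*

**(a)** *The tangent flows of (1.4) at its singular point are exactly the flows $e^{\vartheta J}E_t$, $\vartheta\in\mathbb R$. They are not all equal, and no time slice of any of them is a self-shrinker.*

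**(b)** *There is no real-valued function $\Theta(F,\tau)$, defined for smooth bounded open sets $F$ and $\tau>0$, with all three of the following properties:*

1. *$\Theta(\lambda F,\lambda^{1+s}\tau)=\Theta(F,\tau)$ for all $\lambda>0$;*
2. *$t\mapsto\Theta(F_t,-t)$ is monotone along every smooth flow $(F_t)_{t<0}$;*
3. *if this function is constant, then the $F_t$ are self-shrinkers.*

No continuity, locality or particular form of $\Theta$ is assumed.

*Proof.* The parabolic rescalings of (1.4) are
$$\lambda^{-1}E_{\lambda^{1+s}t}=e^{\omega\log\lambda\,J}E_t.$$
This identifies their limit points as $\lambda\to0$. They are not all equal because $Jx\cdot\nu\not\equiv0$.

Suppose $H_s=c(x-x_0)\cdot\nu$ on $\partial E$. Then the affine field $(h-c)x+cx_0+h\omega Jx$ is tangent to $\partial E$, so its flow preserves $E$. Preservation of the volume gives $c=h$, and preservation of the barycentre gives $x_0=0$. Hence $Jx\cdot\nu\equiv0$, a contradiction. This proves (a).

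By property 1, $\Theta(E_t,-t)$ is periodic in $\log|t|$. By property 2 it is constant. Then property 3 contradicts (a). ∎

The curvature of $E\times\mathbb R^{n-2}$ is a constant multiple of that of $E\subset\mathbb R^2$. So for **every** $s<\bar s(2)$ and every $n\geq3$ there is a cylindrical flow as in (a), and (b) holds for functionals that are also defined on cylinders.

We do not decide the question for $s$ away from $0$. Corollary 2 does exclude any Huisken formula valid on the whole range $s\in(0,1)$.

### Idea of the proof

For small $s$, a round hole of radius $r\asymp2^{-1/s}$ near the centre of $B_1$ is almost stationary. We remove finitely many such holes. They attract each other, and to leading order their centres must form a critical point of a many-body energy $W$.

The fractional perimeter is rotation invariant and has first variation $H_s$ (see [7, §6]). Therefore every smooth bounded set satisfies
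$$
\int_{\partial E}H_s\;Jx\cdot\nu=0.\tag{1.5}
$$
For a solution of (1.3), this identity determines $\omega$ from $\int_{\partial E}(x\cdot\nu)(Jx\cdot\nu)$. Each hole is slightly elongated by the others, and this makes the last integral proportional, to leading order, to an explicit function $D$ of the centres.

The function $D$ vanishes on every configuration with an axis of symmetry. The main difficulty is to find critical points of $W$ with $D\ne0$ that persist under perturbation. We do this in Section 2.

Far-apart nearly spherical components were used for constant nonlocal mean curvature in [1]. The generic drift of patterns without reflection symmetry in non-gradient systems is a known principle of equivariant dynamics [12]. For the Newtonian potential, equal-mass central configurations without reflection symmetry were established with computer assistance in [15]. Our argument uses no numerics.

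## 2. A chiral equilibrium of points

Identify $\mathbb R^2\times\{0\}$ with $\mathbb C$, so that $J$ is multiplication by $\mathrm i$. For a configuration $\mathbf x=(x_1,\dots,x_M)$ of distinct points of $\mathbb C$, set
$$
W(\mathbf x)=\frac12\sum_i|x_i|^2+\sum_{i<j}|x_i-x_j|^{-n},\qquad U_i(y)=\sum_{j\ne i}|y-x_j|^{-n},
$$
$$
D(\mathbf x)=\sum_i\nabla^2U_i(x_i)[x_i,Jx_i].
$$
Given integers $K,m$, let $\mathcal V\cong\mathbb C^m$ be the linear space of configurations of $M=mK$ points of the form $(e^{2\pi\mathrm il/K}\zeta_a)$, with $0\le l<K$ and $1\le a\le m$. These are unions of $m$ regular $K$-gons centred at $0$.

**Proposition 3.** *There are $K,m\ge2$, a bounded open set $\mathcal O\subset\mathbb R^{2m-1}$, and a smooth family $\mathbf x(z)\in\mathcal V$, $z\in\overline{\mathcal O}$, of configurations of distinct points, such that:*

1. *$\partial_{z_1}\mathbf x,\dots,\partial_{z_{2m-1}}\mathbf x,J\mathbf x$ form a real basis of $\mathcal V$;*
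2. *$\nabla_z[W(\mathbf x(z))]$ does not vanish on $\partial\mathcal O$ and has Brouwer degree $\pm1$ in $\mathcal O$;*
3. *$D(\mathbf x(z))<0$ on $\overline{\mathcal O}$.*

In the proof, $m$ is fixed in Step 2, and $o(1)$ refers to the limit $K\to\infty$.

### Step 1. The energy of nested polygons

Let $\mathsf k(t,\vartheta)=(2\cosh t-2\cos\vartheta)^{-n/2}$. If $x_i=e^{t_i+\mathrm i\vartheta_i}$, then
$$|x_i-x_j|^{-n}=e^{-n(t_i+t_j)/2}\,\mathsf k(t_j-t_i,\vartheta_j-\vartheta_i).$$
We have $\partial_{t_i}\partial_{\vartheta_i}W=\nabla^2U_i(x_i)[x_i,Jx_i]+\partial_{\vartheta_i}W$ and $\sum_i\partial_{\vartheta_i}W=0$. Hence
$$D=2\sum_{i<j}e^{-n(t_i+t_j)/2}\,\mathsf k_{t\vartheta}(t_j-t_i,\vartheta_j-\vartheta_i).$$
Pairs with $t_i=t_j$ contribute nothing to this sum.

Write the vertices of the $a$-th polygon as
$$(\lambda K^n)^{1/(n+2)}\exp\big((y_a+\mathrm i\phi_a+2\pi\mathrm il)/K\big),$$
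with $\lambda>0$ to be chosen, and put
$$G(y,\phi)=K^{-n}\sum_{l=0}^{K-1}\mathsf k\Big(\frac yK,\frac{\phi+2\pi l}K\Big).$$
Then $W$ and $D$ are positive constant multiples of
$$
\mathcal W=\sum_a\Big(\frac\lambda2e^{2y_a/K}+\gamma_Ke^{-ny_a/K}\Big)+\sum_{a<b}e^{-\frac{n(y_a+y_b)}{2K}}G(y_b-y_a,\phi_b-\phi_a),
$$
$$
\mathcal D=\sum_{a<b}e^{-\frac{n(y_a+y_b)}{2K}}G_{y\phi}(y_b-y_a,\phi_b-\phi_a).
$$
Here $\gamma_K=\frac12\sum_{l=1}^{K-1}(2K\sin\frac{\pi l}K)^{-n}\to\gamma:=\sum_{l\ge1}(2\pi l)^{-n}$. We need two facts about $G$.

First, $G(y,\pi+\psi)$ is even in $y$ and in $\psi$. By dominated convergence in a complex neighbourhood of $(0,\pi)$, the function $G$ converges there, with all derivatives, to
$$G_\infty=\sum_{l\in\mathbb Z}\big(y^2+(\phi+2\pi l)^2\big)^{-n/2}.$$
At the point $(0,\pi)$,
$$
G_\infty=(2^{n+1}-2)\gamma,\qquad \partial_y^2G_\infty<0<\partial_\phi^2G_\infty.\tag{2.1}
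$$

Second, let $c_j\sim j^{n/2-1}/\Gamma(n/2)$ be the positive Taylor coefficients of $(1-w)^{-n/2}$. Expanding $\mathsf k=e^{-nt/2}|1-e^{-t+\mathrm i\vartheta}|^{-n}$ gives, for $y>0$,
$$
G=b_0(y)+2\sum_{l\ge1}b_l(y)e^{-ly}\cos l\phi,\qquad b_l(y)=K^{1-n}\sum_{j\ge0}c_jc_{j+lK}\,e^{-(2j+n/2)y/K}.\tag{2.2}
$$
Set $\varepsilon=K^{-1/2}$, and let $y/K^{1/n}$ range over a compact subset of $(0,\infty)$. Comparing the sums with integrals in the variable $jy/K$, we obtain, uniformly in $l$,
$$
\begin{gathered}
b_l\asymp\varepsilon\,l^{n/2-1}\ \ (l\ge1),\qquad b_0\asymp y^{1-n},\\
b_0'=-(c_*+o(1))y^{-n},\qquad |b_l^{(k)}|\le C_ky^{-k}b_l\ \ (l\geq0),
\end{gathered}\tag{2.3}
$$
where $c_*>0$ depends only on $n$.

### Step 2. Blocks and their radii

Fix a large integer $N$, and let $p=3N+1$ and $q=4N+2$. We arrange the polygons in blocks $1,\dots,q$, ordered from the inside out.

- Blocks $p$ and $q$ are *single*. Each contains one polygon, with coordinates $(y,\phi)=(Y_p,\Phi_p)$ and $(Y_q,\Phi_q+\pi/2)$ respectively.
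- Every other block $j$ is *double*. It contains two polygons, with coordinates
$$(Y_j+\eta_j,\ \Phi_j+\psi_j),\qquad (Y_j-\eta_j,\ \Phi_j+\pi-\psi_j).$$

Let $k_j\in\{1,2\}$ be the number of polygons in block $j$. Thus $m=8N+2$.

We will see that neighbouring blocks lock their relative angles through the harmonic $l=2$. The two single blocks are then held a quarter period apart. They exert a small nonzero torque on each other through the harmonic $l=1$, and this makes $D\ne0$.

By (2.1), a block with $Y_j=Ku$ and $\eta_j=\psi_j=0$ has limiting energy $V_{k_j}(u)$, where
$$V_k(u)=\tfrac12k\lambda e^{2u}+k^{n+1}\gamma e^{-nu}.$$
Choose $\lambda$ so that $\sum_jV_{k_j}'(0)=0$. Then $n\gamma<\lambda<2^nn\gamma$, so $f_0:=-V_2'(0)>0$ and $V_1'(0)=2Nf_0$.

Let $g\in\{1,\dots,q-1\}$ label the gap between blocks $g$ and $g+1$, and put $\Pi_g=\sum_{j>g}V_{k_j}'(0)$. Then
$$\Pi_g=gf_0\quad(g<p),\qquad \Pi_g=(N+g-p)f_0\quad(g\ge p).$$
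For $\xi\in(0,\infty)^{q-1}$ write $\xi_{ij}=\sum_{i\le g<j}\xi_g$. The function
$$\sum_g\Pi_g\xi_g+\frac{c_*}{n-1}\sum_{i<j}k_ik_j\,\xi_{ij}^{1-n}$$
is positive and proper, and its Hessian is positive definite. Its unique critical point $\xi^*$ satisfies
$$
\Pi_g=c_*\sum_{i\le g<j}k_ik_j\,(\xi^*_{ij})^{-n}.\tag{2.4}
$$

We claim that, for $N$ large,
$$
2\xi_g^*<\xi_{pq}^*\qquad(p\le g<q).\tag{2.5}
$$
Put $\zeta=(f_0/c_*)^{1/n}\xi^*$. For these $g$ we have $N\le\Pi_g/f_0\le2N$. So (2.4) gives $\zeta_g^{-n}\le 2N$ and $N\le 4q^2\zeta_g^{-n}$, that is,
$$(2N)^{-1/n}\le\zeta_g\le C(n)N^{1/n}.$$
In particular $\zeta_{pq}\ge cN^{1-1/n}$, which proves (2.5) if $n\ge3$.

If $n=2$, multiply (2.4) by $\zeta_g$ and sum over $p\le g<q$. Cauchy–Schwarz and the bound $\sum_{i=p}^{q-k}\zeta_{i,i+k}\le k\zeta_{pq}$ give
$$
2N\zeta_{pq}\ge\sum_{p\le i<j\le q}\frac1{\zeta_{ij}}\ge\sum_{k=1}^{N+1}\frac{(N+2-k)^2}{k\,\zeta_{pq}}.
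$$
Thus $\zeta_{pq}\ge c\sqrt{N\log N}$, and (2.5) follows again. We now fix $N$.

### Step 3. The domain

Set $\Phi_1=0$, and use as coordinates $z$ the variables
$$u=Y_1/K,\qquad d_g=Y_{g+1}-Y_g,\qquad \varphi_g=\Phi_{g+1}-\Phi_g,\qquad \eta_j,\ \psi_j.$$
Varying $\Phi_1$ at fixed $z$ rotates the configuration, so property 1 of the proposition holds.

Write $d_g=K^{1/n}\xi_g$ and consider the map
$$
\mathcal R(u,\xi)=\bigg(\sum_jV_{k_j}'(u),\ \Big(\sum_{j>g}V_{k_j}'(u)-c_*e^{-nu}\sum_{i\le g<j}k_ik_j\xi_{ij}^{-n}\Big)_g\bigg).
$$
It vanishes at $(0,\xi^*)$, where its Jacobian is block triangular and invertible. Fix a closed ball $\mathcal B$ around this point that contains no other zero, and on which $\xi$ is positive and satisfies the strict inequalities (2.5).

Define
$$
e_{ij}=e^{-|Y_i-Y_j|},\qquad\alpha_j=e_{pj},\qquad\beta_j=e_{qj},\qquad\varphi_{ij}=\Phi_j-\Phi_i,
$$
$$
\sigma=K^{-1/3},\qquad \tau_g=e_{pq}\ \ (g\ge p),\qquad\tau_g=e_{pq}e^{-2d_g}\ \ (g<p).
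$$
Note that $\sigma^2\ll\varepsilon\ll\sigma$, and that $e_{ij}\le e^{-cK^{1/n}}$ for $i\neq j$.

Write $\varphi_g=\tau_ge^{2d_g}\hat\varphi_g$. Let $\mathcal Q$ be the set of all $z$ such that
$$
\begin{gathered}
(u,\xi)\in\mathcal B,\qquad|\eta_j|\le\sigma\alpha_j,\qquad|\psi_j|\le\sigma\beta_j,\\
|\hat\varphi_g|\le R\ \ (g\ge p),\qquad|\hat\varphi_g|\le R'\ \ (g<p).
\end{gathered}
$$
The constants $R,R'$ will be chosen independently of $K$. In the variables $(u,\xi,\eta_j/\sigma\alpha_j,\psi_j/\sigma\beta_j,\hat\varphi_g)$, the set $\mathcal Q$ is the product of $\mathcal B$ and a box. For large $K$, the points of each configuration in $\mathcal Q$ are distinct. By (2.5), $\varphi_g=o(1)$ on $\mathcal Q$.

The triangle inequality gives
$$
\begin{gathered}
e_{ij}\alpha_i\le\alpha_j,\qquad e_{ij}\beta_i\le\beta_j,\qquad\alpha_i\alpha_j\le e_{ij},\qquad\beta_i\beta_j\le e_{ij},\\
\alpha_i\beta_i\le\tau_g\quad\text{if }i\le g.
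\end{gathered}\tag{2.6}
$$
Moreover, on $\mathcal Q$ and for all $i\ne j$,
$$
e_{ij}\alpha_i|\varphi_{ij}|\le C_{R,R'}\,\beta_j,\qquad e_{ij}\beta_i|\varphi_{ij}|\le C_{R,R'}\,\alpha_j.\tag{2.7}
$$
To prove the first inequality, take a gap $g$ between $i$ and $j$. The path $Y_j\to Y_i\to Y_p\to Y_q$ has length at least $|Y_j-Y_q|$, so $e_{ij}\alpha_ie_{pq}\le\beta_j$. This bounds the contribution of $\varphi_g$ when $g<p$.

When $g\ge p$, the path crosses gap $g$ at least twice, so its length is at least $|Y_j-Y_q|+2d_g$. Hence $e_{ij}\alpha_ie_{pq}e^{2d_g}\le\beta_j$, as required. The second inequality follows in the same way from the path $Y_j\to Y_i\to Y_q\to Y_p$.

### Step 4. The interaction between blocks

Let $I_{ij}^l$ be the part of $\mathcal W$ that comes from the $l$-th harmonic in (2.2) and from pairs of polygons in blocks $i<j$. The function $I^0_{ij}$ does not depend on the angles and is even in $\eta_i$ and in $\eta_j$.

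For $l\ge1$, the function $I_{ij}^l$ is a sum of at most four terms
$$
\varepsilon\,e_{ij}^{\,l}\,A\;\mathrm{Re}\big(\chi_i\chi_j\,e^{\mathrm il\varphi_{ij}}\big),\tag{2.8}
$$
one for each choice of the factors $\chi_i,\chi_j$ from the following table.

| | double block $j$ | block $p$ | block $q$ |
|---|---|---|---|
| $l$ odd | $\eta_j$ or $\mathrm i\psi_j$ | $1$ | $\mathrm i$ |
| $l$ even | $1$ or $\mathrm i\eta_j\psi_j$ | $1$ | $1$ |

Here $A$ is a real function of $Y_i,Y_j$ and of the variables $\eta,\psi$ of the two blocks. It is even in each variable $\eta$ or $\psi$. Together with its first two derivatives, it is bounded by $Ce^l$, with $C$ independent of $K,R,R'$.

To see this, label the polygons of a double block by $\varsigma=\pm1$. Then
$$e^{\mathrm il\phi}=\varsigma^le^{\mathrm il\Phi_j}(\cos l\psi_j+\mathrm i\varsigma\sin l\psi_j).$$
The radial factor is a real smooth function of $\varsigma\eta_j$, so it has the form $A'+\varsigma\eta_jA''$ with $A',A''$ even in $\eta_j$. Summing over $\varsigma$ keeps exactly the entries in the table. The bounds follow from (2.3). Since $e_{ij}\to0$, all sums over $l$ below converge geometrically.

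We call the following terms *principal*:

- the term with $l=1$ and $(i,j)=(p,q)$, for which $A\asymp1$ by (2.3);
- for each $g$, the term with $l=2$, $(i,j)=(g,g+1)$ and $\chi_i=\chi_j=1$, for which $|A|\asymp1$ by (2.3).

### Step 5. The radial and internal equations

The terms (2.8) and their derivatives are exponentially small. So (2.1) and (2.3) give, uniformly on $\mathcal Q$,
$$
\big(\partial_u\mathcal W,\ (K\partial_{d_g}\mathcal W)_g\big)=\mathcal R(u,\xi)+o(1).\tag{2.9}
$$

For a double block $j$ we claim that
$$
\begin{aligned}
\partial_{\eta_j}\mathcal W&=-(c'e^{-nu}+o(1))\,\eta_j+O(\varepsilon\alpha_j),\\
\partial_{\psi_j}\mathcal W&=(c''e^{-nu}+o(1))\,\psi_j+O(\varepsilon\beta_j),
\end{aligned}\tag{2.10}
$$
with constants $c',c''>0$.

The leading terms come from the internal interaction $e^{-nY_j/K}G(2\eta_j,\pi+2\psi_j)$ and from (2.1). Consider the remaining contributions to $\partial_{\eta_j}\mathcal W$. By evenness, the one-polygon energies, the terms with $l=0$, and the derivatives falling on $A$ in (2.8) all contribute $o(|\eta_j|)$.

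If the derivative falls on $\chi_j$, and $i$ is the other block, the contribution is at most
$$
C\varepsilon\,e_{ij}\big(\alpha_i+\beta_i|\varphi_{ij}|\big)\quad(l\text{ odd}),\qquad C\varepsilon\,e_{ij}^2\,\beta_j\big(|\varphi_{ij}|+\alpha_i\beta_i\big)\quad(l\text{ even}).
$$
Both are $O(\varepsilon\alpha_j)$ by (2.6) and (2.7). The estimate for $\psi_j$ is the same, with $\alpha$ and $\beta$ exchanged.

### Step 6. The angular equations

Call the $\varphi_{ij}$-derivative of a term (2.8) its *torque*. Then $\partial_{\varphi_g}\mathcal W$ is the sum of all torques with $i\le g<j$. Since all $\varphi_{ij}$ are $o(1)$, the principal torques are
$$
\begin{aligned}
T&=-\varepsilon e_{pq}A\cos\varphi_{pq}\asymp-\varepsilon e_{pq},\\
T_g&=-2\varepsilon e^{-2d_g}A\sin2\varphi_g=\varepsilon\tau_gA_g\hat\varphi_g,
\end{aligned}\tag{2.11}
$$
where $|A_g|\asymp1$ and $A_g$ has constant sign on $\mathcal Q$. We now estimate the non-principal torques with $i\le g<j$.

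*Terms with $\chi_i\chi_j$ imaginary.* If $(i,j)\ne(p,q)$, then (2.6) gives
$$e_{ij}^{\min(l,2)}|\chi_i\chi_j|\le\sigma\alpha_i\beta_i\le\sigma\tau_g.$$
If $(i,j)=(p,q)$, then $l\ge3$. In both cases these torques sum to $o(\varepsilon\tau_g)$.

*Terms with $\chi_i\chi_j$ real.* The torque contains the factor $\sin l\varphi_{ij}$. For $l=1$, (2.6) gives $|\chi_i\chi_j|\le\sigma e_{ij}$. So these torques sum to at most $C\varepsilon e_{ij}^2|\varphi_{ij}|$ in absolute value.

If $j=i+1$, the principal term has been excluded, and the sum is $o(\varepsilon e_{ij}^2|\varphi_{ij}|)=o(\varepsilon\tau_g)$. If $j>i+1$, we use
$$e_{ij}^2|\varphi_{ij}|\le\sum_{i\le g'<j}e_{ij}^2\,e^{2d_{g'}}\tau_{g'}|\hat\varphi_{g'}|.$$
Each summand is $o(\tau_g)$, except when $g<p\le g'$. In that case it is at most $R\tau_g$.

Altogether, with $C$ independent of $R$ and $R'$,
$$
\begin{aligned}
\partial_{\varphi_g}\mathcal W&=T_g+T+o(\varepsilon e_{pq})&&(g\ge p),\\
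|\partial_{\varphi_g}\mathcal W-T_g|&\le(CR+o(1))\,\varepsilon\tau_g&&(g<p).
\end{aligned}\tag{2.12}
$$

### Step 7. The degree and the sign of $D$

Choose $R$ large, then $R'\gg R$, and then $K$ large. By (2.10)–(2.12) and $\varepsilon\ll\sigma$, each of $\partial_{\eta_j}\mathcal W$, $\partial_{\psi_j}\mathcal W$, $\partial_{\varphi_g}\mathcal W$ has strict and opposite signs on the two corresponding faces of $\mathcal Q$.

Multiply the $d_g$-components of $\nabla_z\mathcal W$ by $K$. By (2.9) and these signs, the linear homotopy from the resulting map to
$$\big(\mathcal R,\ \pm\eta_j/\sigma\alpha_j,\ \pm\psi_j/\sigma\beta_j,\ \pm\hat\varphi_g\big)$$
has no zero on $\partial\mathcal Q$. Hence $\nabla_z\mathcal W$ has degree $\pm1$ in $\mathcal Q$.

We now compute $\mathcal D$ at a critical point in $\mathcal Q$. By evenness of $G$, the pair of polygons inside a double block contributes
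$$O(|\eta_j\psi_j|)=O(\sigma^2e_{pq})=o(\varepsilon e_{pq}).$$
The rest of $\mathcal D$ is the sum of all the torques, with $b_l$ replaced by $b_l'-lb_l$. The upper bounds of Step 6 apply unchanged, and $\tau_g=o(e_{pq})$ for $g<p$. So everything is $o(\varepsilon e_{pq})$ except the terms corresponding to $T$ and to $T_g$ with $g\geq p$. By (2.3), the replacement multiplies these by $-l+o(1)$. Therefore
$$\mathcal D=-T-2\sum_{g=p}^{q-1}T_g+o(\varepsilon e_{pq}).$$
At a critical point, (2.12) gives $T_g=-T+o(\varepsilon e_{pq})$ for each of these $N+1$ gaps. By (2.11),
$$\mathcal D=(2N+1)\,T+o(\varepsilon e_{pq})<0.$$
Fix $K$ large, and let $\mathcal O$ be a small neighbourhood of the compact set of critical points in $\mathcal Q$. Then property 3 holds, and property 2 follows by excision. ∎

## 3. Nearly spherical sets, uniformly as $s\to0$

For a function $v$ on $\mathbb S$, let
$$
\Omega_v=\{t\theta:\theta\in\mathbb S,\ 0\le t<e^{v(\theta)}\},\qquad X_v=e^v\theta,\qquad\nu_v=\frac{\theta-\nabla v}{\sqrt{1+\nabla v\cdot\nabla v}},
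$$
and put $H[v](\theta)=H_s(X_v(\theta),\Omega_v)$. From now on $s\le1/2$.

By (1.1) and Newton's theorem,
$$
sh=\int_{\mathbb S}|\theta-e_1|^{2-n-s}\,d\theta=|\mathbb S|\,(1+O(s)).\tag{3.1}
$$
Let $P_k$ be the projection onto the space $\mathcal H_k$ of spherical harmonics of degree $k$. The linearization $L$ of $H$ at $0$ acts on $\mathcal H_k$ as multiplication by
$$
\Lambda_0=-sh,\qquad\Lambda_1=0,\qquad\Lambda_k=h\mu_k(s)\asymp k^{1+s}\quad(k\ge2).\tag{3.2}
$$
See [7, §§2 and 6] and [5, §2].

To control the dependence on $s$ we work in a Banach algebra. For an irreducible representation $\pi$ of $O(n)$, let $\deg\pi$ be the least $k$ such that $\pi$ occurs in $(\mathbb C^n)^{\otimes k}$. The weight $e^{\deg\pi}$ is submultiplicative under tensor products. By [13, Proposition 3.1], the functions on $O(n)$ with
$$\|f\|=\sum_\pi e^{\deg\pi}\,\dim\pi\;\|\hat f(\pi)\|_{\rm trace}<\infty$$
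therefore form a Banach algebra under pointwise multiplication. It is a weighted version of Eymard's Fourier algebra [8], and translations act on it isometrically.

Let $\mathcal A$ be the closed subalgebra of functions $g\mapsto f(ge_1)$, with $f:\mathbb S\to\mathbb C$. On $\mathcal A$,
$$\|f\|=\sum_ke^k\sqrt{\dim\mathcal H_k}\,\|P_kf\|_{L^2},$$
where $L^2$ refers to the normalized measure. All elements of $\mathcal A$ are smooth. Let $\mathcal X\subset\mathcal A$ be the Banach space with norm
$$\|v\|_{\mathcal X}=\sum_k(1+k)^{1+s}\|P_kv\|.$$

**Lemma 4.** *There are $c,C>0$, depending only on $n$, such that $H[v]$ and the components of $X_v$ and $\nu_v$ extend to holomorphic maps from $\{\|v\|_{\mathcal X}<c\}$ to $\mathcal A$, with*
$$\|H[v]\|\le Cs^{-2},\qquad\|X_v\|+\|\nu_v\|\le C.$$

*Proof.* Let $R_t$ be the rotation by the angle $t$ in the $(e_1,e_2)$-plane, and let $\Delta_t(g)=v(gR_te_1)-v(ge_1)$.

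If $v\in\mathcal H_k$, then $t\mapsto v(\,\cdot\,R_te_1)$ is a Banach-space-valued trigonometric polynomial of degree at most $k$, with constant norm $\|v\|$. By Bernstein's inequality, its $j$-th derivative has norm at most $k^j\|v\|$. Summing over $k$, for $v\in\mathcal X$ and $0<t\le\pi$ we get
$$
\|\Delta_t\|\le t\|v\|_{\mathcal X},\qquad\|\Delta_t-\sin t\,\partial_t\Delta_t\|\le C\sum_k\min(k^2t^2,kt)\,\|P_kv\|.\tag{3.3}
$$
The same argument in each $(e_1,e_j)$-plane gives $\|\nabla v\|\le C\|v\|_{\mathcal X}$. The claims about $X_v$ and $\nu_v$ follow by power series.

In geodesic polar coordinates, (1.1) reads
$$
H[v]=\frac{2|S^{n-2}|}s\,e^{-sv}\;\mathsf M\!\int_0^\pi e^{(n-2-s)\Delta_t/2}\,\frac{e^{\Delta_t}-\cos t-\sin t\,\partial_t\Delta_t}{(2\cosh\Delta_t-2\cos t)^{(n+s)/2}}\,\sin^{n-2}t\,dt,
$$
where $\mathsf M$ averages over right translations by the stabilizer of $e_1$.

By (3.3), in the algebra norm,
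$$2\cosh\Delta_t-2\cos t=(2-2\cos t)\big(1+O(\|v\|_{\mathcal X}^2)\big),$$
and the numerator equals $\Delta_t-\sin t\,\partial_t\Delta_t+O(t^2)$. So the integrand is holomorphic in $v$ when $c$ is small. Finally,
$$\int_0^\pi\min(k^2t^2,kt)\,t^{-2-s}\,dt\le Ck^{1+s}/s.$$
Hence the integral converges absolutely and is bounded by $C/s$. It is a bounded pointwise limit of holomorphic maps, so it is holomorphic. ∎

We write $\tilde O(a)$ for a quantity of norm at most $Cs^{-C}a$, with $C$ independent of $s$. Let $Q(v)=H[v]-h-Lv$. If $a$ is a constant function, so is $Q(a)$. Cauchy's estimates give, for small arguments,
$$
Q(v)=\tilde O(\|v\|_{\mathcal X}^2),\qquad Q(a+w)-Q(a)=\tilde O\big((|a|+\|w\|_{\mathcal X})\|w\|_{\mathcal X}\big).\tag{3.4}
$$

## 4. Proof of Theorem 1

Fix $K$, $m$, $\mathcal O$ and $\mathbf x(z)$ as in Proposition 3. They depend only on $n$. In this section $o(1)$ refers to the limit $s\to0$.

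### Step 1. Scales and ansatz

Define $r,\delta,\ell,\kappa,\omega_0$ by
$$
hr^{-s}=\frac{2|\mathbb S|}s,\qquad2|B_1|\,\delta^{n+2+s}=hr^{1+s},\qquad\ell=\frac r\delta,
$$
$$
\kappa=2|B_1|\,\delta^{n+s},\qquad\omega_0=\frac{n+1}{n+2}\,\frac{\kappa\delta^2}{\Lambda_2}.
$$
Then $hr^s\ell=\kappa\delta$. By (3.1), $r\asymp2^{-1/s}$. Hence $\delta\le e^{-c/s}$ and $\delta^s\asymp1$, and
$$
\kappa\asymp\delta^n,\qquad\ell\asymp s\delta^{n+1},\qquad r\asymp s\delta^{n+2},\qquad\omega_0\asymp\delta^{n+2}.\tag{4.1}
$$
In particular $\tilde O(\delta)=o(1)$.

Let $I\subset(-\infty,0)$ be a compact interval whose interior contains $D(\mathbf x(z))/|\mathbf x(z)|^2$ for all $z\in\overline{\mathcal O}$. For $(z,\hat\omega)\in\overline{\mathcal O}\times I$, set $\mathbf x=\mathbf x(z)$ and $\omega=\omega_0\hat\omega$. All estimates below are uniform in $(z,\hat\omega)$.

We look for a set of the form
$$E=\Omega_{v_0}\setminus\bigcup_{i=1}^M\big(\ell x_i+r\,\overline{\Omega_{v_i}}\big).$$
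For $i\ge1$ we take $v_i=a_i+w_i$, with $a_i$ constant and $P_0w_i=P_1w_i=0$. The unknown $v=(v_0,\dots,v_M)$ ranges over the open unit ball of the norm
$$
\|v\|_*=\max\Big\{\delta^{-n(n+1)}\|v_0\|_{\mathcal X},\ \max_i\delta^{-1}|a_i|,\ \max_i\delta^{-n-1}\|w_i\|_{\mathcal X}\Big\}.
$$
For real $v$ and small $s$, the holes are disjoint and $E$ is smooth, bounded and connected. We abbreviate $\Omega_i=\Omega_{v_i}$, $X_i=X_{v_i}$ and $\nu_i=\nu_{v_i}$.

Let $\mathcal F=H_s(x,E)-h(x+\omega Jx)\cdot\nu$ be the defect in (1.3). Put $F_0=\mathcal F(X_0)$ and $F_i=-r^s\mathcal F(\ell x_i+rX_i)$ for $i\geq1$. On the $i$-th hole $\nu=-\nu_i$. So the first formula in (1.1) gives
$$
F_0=H[v_0]-h(1+\omega J)X_0\cdot\nu_0+2r^n\sum_{j\ge1}\int_{\Omega_j}|X_0-\ell x_j-ry|^{-n-s}\,dy,
$$
$$
F_i=H[v_i]-h-\Xi_i-\kappa\Psi_i(\delta X_i)-\kappa\delta\,(1+\omega J)(x_i+\delta X_i)\cdot\nu_i,
$$
where
$$
\Psi_i(\zeta)=\frac1{|B_1|}\sum_{j\ne0,i}\int_{\Omega_j}|x_i-x_j+\zeta-\delta y|^{-n-s}\,dy,
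$$
$$
\Xi_i=2r^s\Big(\int_{\Omega_0^c}|\ell x_i+rX_i-y|^{-n-s}\,dy-\frac{|\mathbb S|}s\Big).
$$

Write each volume integral in the coordinates $y=te^{v_j(\theta')}\theta'$, and read $|\zeta|^2$ as $\zeta\cdot\zeta$. In each integrand, the squared distance is then a positive number times an element of $\mathcal A$ close to $1$. By the binomial series and Lemma 4, $F_0,\dots,F_M$ are holomorphic $\mathcal A$-valued functions on $\{\|v\|_*<1\}$. They depend continuously on $(z,\hat\omega)$.

### Step 2. The outer boundary

The last term of $F_0$ is a constant of size $O(r^n)$ plus $O(r^n\ell)$. The terms quadratic in $v_0$ are $\tilde O(\delta^{2n(n+1)})$. Thus
$$
F_0=L_0v_0+C_0+\tilde O(\delta^{n^2+3n+1}),\qquad L_0=L-h+h\omega\,J\theta\cdot\nabla,\tag{4.2}
$$
where $C_0=O(\delta^{n(n+2)})$ is a constant function.

On constants, $L_0=-(1+s)h$. We claim that
$$
\|L_0^{-1}\|_{\mathcal A\to\mathcal X}=\tilde O(\delta^{-n-2}).\tag{4.3}
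$$
On $\mathcal H_k$, the operator $L_0$ is the real scalar $\Lambda_k-h$ plus a skew-adjoint operator. If $k\le1$ or $\mu_k\ge2$, then $|\Lambda_k-h|\ge c(1+k)^{1+s}$. For all other $k$ we have $k^{1+s}\le C/s$, and there are two cases.

- If $n\ge3$, then (1.2) and $\mu_k'\ge1$ give $|\Lambda_k-h|\ge h\,2^{-1/s}\ge c\delta^{n+2}$.
- If $n=2$, the skew-adjoint part has eigenvalues $\pm\mathrm ih\omega k$, of modulus at least $c\delta^{n+2}$.

This proves (4.3). In the plane the rotation itself removes the resonance, which is why (1.2) is not needed there.

### Step 3. The holes

Let $U_i^s(y)=\sum_{j\ne i}|y-x_j|^{-n-s}$ for $y\in\mathbb R^n$, and let $S_i$ be the trace-free part of $\nabla^2U_i^s(x_i)$. We use three estimates.

- We have $\Psi_i(\zeta)=U_i^s(x_i+\zeta)+O(\delta)$ on a fixed complex ball around $0$.
- We have $X_i=e^{a_i}\theta+O(\delta^{n+1})$ and $\nu_i=\theta+O(\delta^{n+1})$.
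- The function $\zeta\mapsto\int_{B_1^c}|\zeta-y|^{-n-s}dy$ is even and equals $|\mathbb S|/s$ at $0$. So $\Xi_i=\tilde O(\ell^2+\|v_0\|_{\mathcal X})=\tilde O(\delta^{2n+2})$.

Expanding $\Psi_i$ to second order gives
$$
F_i=Lv_i+Q(v_i)-C_i-\kappa\delta\,f_i^0\cdot\theta-\tfrac12\kappa\delta^2S_i[\theta,\theta]+\tilde O(\delta^{n+3}).\tag{4.4}
$$
Here $C_i=O(\delta^n)$ is a constant function, and $f_i^0=x_i+\nabla U_i^s(x_i)+O(\delta)$ is a constant vector.

By (3.2), $L^{-1}(1-P_1)$ is bounded from $\mathcal A$ to $\mathcal X$, uniformly in $s$. Consider the map
$$v\longmapsto\Big(v_0-L_0^{-1}F_0,\ \big(v_i-L^{-1}(1-P_1)F_i\big)_{i\ge1}\Big).$$
By (3.4) and (4.2)–(4.4), its three types of components have sizes
$$\tilde O(\delta^{n^2+2n-1}),\qquad\tilde O(\delta^2),\qquad\tilde O(\delta^{n+2}).$$
So it maps the unit ball of $\|\cdot\|_*$ holomorphically into a ball of radius $\tilde O(\delta)$. By Cauchy's estimates, it is a contraction of the closed ball of radius $1/2$ when $s$ is small.

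From now on $v$ is its fixed point. It satisfies $\|v\|_*=\tilde O(\delta)$ and depends continuously on $(z,\hat\omega)$. By uniqueness, $v$ is real and $E$ is invariant under the group $\mathbb Z_K\times O(n-2)$, which commutes with $J$ and permutes the $x_i$. In particular $E$ has barycentre $0$.

At the fixed point, $a_i=\tilde O(\delta^2)$ and $w_i=\tilde O(\delta^{n+2})$. So $Q(v_i)$ is a constant plus $\tilde O(\delta^{n+4})$. Projecting (4.4) onto the harmonics of degree at least $2$ gives
$$
w_i=\frac{\kappa\delta^2}{2\Lambda_2}\,S_i[\theta,\theta]+\tilde O(\delta^{n+3})\quad\text{in }\mathcal X.\tag{4.5}
$$
The remaining defect lies in degree $1$:
$$
F_0=0,\qquad F_i=-\kappa\delta\,f_i\cdot\theta,\qquad\mathbf f:=(f_1,\dots,f_M)=\nabla W(\mathbf x)+o(1).\tag{4.6}
$$
By the symmetry of $E$, we have $\mathbf f\in\mathcal V$.

### Step 4. The rotation speed

Define
$$\mathcal M=\int_{\partial E}\big((x+\omega Jx)\cdot\nu\big)\,(Jx\cdot\nu).$$
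We claim that
$$
\mathcal M=|B_1|\,r^{n-1}\ell^2\omega_0\,\big(\hat\omega|\mathbf x|^2-D(\mathbf x)+o(1)\big).\tag{4.7}
$$

*The outer boundary.* We have
$$
\int_{\partial\Omega_0}(x\cdot\nu)(Jx\cdot\nu)=-\int_{\mathbb S}\frac{e^{(n+1)v_0}\,J\theta\cdot\nabla v_0}{\sqrt{1+|\nabla v_0|^2}}=O(\|v_0\|_{\mathcal X}^3),
$$
because the numerator alone integrates to zero. Also $\omega\int_{\partial\Omega_0}(Jx\cdot\nu)^2=O(\omega_0\|v_0\|_{\mathcal X}^2)$. The total is $O(\omega_0\delta^{2n^2+2n})$. This is negligible in (4.7), since $r^{n-1}\ell^2\asymp s^{n+1}\delta^{n^2+3n}$.

*The holes.* On $\partial\Omega_i$ we have
$$X_i\cdot\nu_i=e^{a_i}+O(\|w_i\|_{\mathcal X}),\qquad JX_i\cdot\nu_i=O(\|w_i\|_{\mathcal X}),\qquad\int_{\partial\Omega_i}\nu_i=0.$$
So the $i$-th hole contributes
$$
r^{n-1}\ell^2\Big(\mathsf N_i[x_i+\omega Jx_i,\ Jx_i]+\tilde O(\delta^{n+3})\Big),
$$
where
$$
\mathsf N_i=\int_{\partial\Omega_i}\nu_i\otimes\nu_i=\int_{\mathbb S}e^{(n-1)v_i}\,\frac{(\theta-\nabla w_i)\otimes(\theta-\nabla w_i)}{\sqrt{1+|\nabla w_i|^2}}.
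$$

Let $w=S[\theta,\theta]$ with $S$ symmetric and trace-free. Then
$$\nabla w=2S\theta-2w\theta,\qquad\int_{\mathbb S}\theta\otimes\theta=|B_1|\,\mathrm{Id},\qquad\int_{\mathbb S}w\,\theta\otimes\theta=\frac{2|B_1|}{n+2}S.$$
The first variation of $\int\nu\otimes\nu$ at the sphere, in the direction $w$, is therefore
$$
\int_{\mathbb S}\Big((n+3)\,w\,\theta\otimes\theta-2\,\theta\otimes S\theta-2\,S\theta\otimes\theta\Big)=-\frac{2(n+1)}{n+2}\,|B_1|\,S.
$$
By (4.5) and the definition of $\omega_0$,
$$\mathsf N_i=|B_1|\,e^{(n-1)a_i}\,(\mathrm{Id}-\omega_0S_i)+\tilde O(\delta^{n+3}).$$
Finally, $x_i\cdot Jx_i=0$, $|Jx_i|=|x_i|$, and $\sum_iS_i[x_i,Jx_i]=D(\mathbf x)+o(1)$. This proves (4.7).

### Step 5. Conclusion

Consider the continuous map on $\overline{\mathcal O}\times I$ given by
$$
(z,\hat\omega)\longmapsto\Big((\mathbf f\cdot\partial_{z_k}\mathbf x)_{k=1}^{2m-1},\ \frac{\mathcal M}{|B_1|r^{n-1}\ell^2\omega_0}\Big).
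$$
By (4.6) and (4.7), as $s\to0$ it converges uniformly to
$$\big(\nabla_z[W(\mathbf x(z))],\ \hat\omega|\mathbf x|^2-D(\mathbf x)\big).$$
The last component of the limit is negative at the left endpoint of $I$ and positive at the right endpoint. By Proposition 3, the limit map has degree $\pm1$. Hence, for every small admissible $s$, there is $(z,\hat\omega)$ with
$$\mathcal M=0,\qquad\mathbf f\cdot\partial_{z_k}\mathbf x=0\quad\text{for all }k.$$

For these parameters, (1.5) gives
$$\int_{\partial E}\mathcal F\;Jx\cdot\nu=-h\mathcal M=0.$$
By (4.6), the left side is a nonzero multiple of
$$
\sum_{i\ge1}\int_{\partial\Omega_i}(f_i\cdot\theta)\,\big(J(x_i+\delta X_i)\cdot\nu_i\big)=|B_1|\,\mathbf f\cdot J\mathbf x+o(1)\,|\mathbf f|.
$$
So $\mathbf f\in\mathcal V$ is orthogonal to every $\partial_{z_k}\mathbf x$ and satisfies $|\mathbf f\cdot J\mathbf x|\le o(1)|\mathbf f|$. Property 1 of Proposition 3 and the compactness of $\overline{\mathcal O}$ force $\mathbf f=0$ for small $s$.

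Thus $\mathcal F\equiv0$, which is the equation in (1.3), with $\omega=\omega_0\hat\omega\ne0$. On the $i$-th hole,
$$Jx\cdot\nu=-\ell\,\big(Jx_i\cdot\theta+o(1)\big),$$
which does not vanish identically because $|x_i|$ is bounded away from $0$. This completes the proof of Theorem 1. ∎
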